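# The polynomial time degrees of recursive sets are rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Order the recursive languages by polynomial time Turing reducibility, and identify equivalent languages. Haught and Slaman asked whether the resulting countable partial order has a nontrivial automorphism, and showed that one of its ideals does. We prove that the whole order has none. More generally, every isomorphism between two of its upper cones is an identity map. So the position of a decidable problem in the order determines the problem up to polynomial time equivalence. No complexity-theoretic hypothesis is used, and the proof is self-contained.

## 1 Introduction

Polynomial time Turing reducibility, introduced by Cook [3], compares decidable problems by difficulty. Its degrees form a countable upper semilattice $\mathbf R$, whose least element is the class P. The order remembers which problems reduce to which. It has no explicit record of strings, lengths or running times, and it is natural to ask how much of this information it retains.

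A good deal is known about $\mathbf R$. Ladner [7] proved that it is dense. Ambos-Spies [1] showed that its intervals are not all alike. Shinoda and Slaman [12] interpreted arithmetic in it, and Shore and Slaman [13] decided its two-quantifier theory. None of these results says whether two different degrees can occupy the same position in the order.

That question was studied by Haught and Slaman [5]. They asked whether $\mathbf R$ is *rigid*, that is, has no automorphism except the identity, and they constructed a nontrivial automorphism of an ideal of $\mathbf R$. To our knowledge the question for $\mathbf R$ itself has remained open. The Turing degrees were recently announced to be rigid [10], but that argument needs a definable function on Cantor space representing the automorphism. An automorphism of $\mathbf R$ comes with no such function.

The purpose of this paper is to prove that $\mathbf R$ is rigid. The same proof shows that all its upper cones are rigid and that no two of them are isomorphic. The precise statement is Theorem 4.1.

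## 2 An informal overview of the argument

Measure a string by the double logarithm of its length, and call this its *scale*. A polynomial time reduction can raise the scale only by a constant. So, up to bounded error, it makes sense to ask at which scales a language brings new information.

We first show that an automorphism respects the separation of such sets of scales (Section 5). It therefore pairs each sparse set $M$ of scales with some set $N$ of scales (Section 6). At this point $N$ could lie anywhere.

Suppose $N$ is sparse as well. The automorphism then matches the subsets of $M$ with the subsets of $N$. It also respects the operation of postponing information from one point of $M$ to a later one. That operation is expressive enough to run a register machine, which forces the $k$th point of $M$ to correspond to the $k$th point of $N$, up to a fixed shift (Section 7).

A counting argument then shows that corresponding points have almost the same scale, because a smaller scale has too few strings to hold the information of a larger one (Section 8). Finally, every degree is determined by its relations to the degrees of sparse sets (Section 9).

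## 3 Scales, predictors and supports

**Convention 3.1.** A *language* is a set of binary strings. All languages and sets of natural numbers are recursive, unless they are variables ranging over a whole Cantor space. "Almost all" means all but finitely many. We write $\subseteq^*$ and $=^*$ for inclusion and equality modulo finite sets, and $\triangle$ for symmetric difference.

A *functional* is an oracle machine with a polynomial clock, possibly with several oracles. We write $X\le Y$ if $X=\Phi(Y)$ for some functional $\Phi$, and $X\equiv Y$ if $X\le Y\le X$. The join $X\oplus Y$ is the pair $(X,Y)$, regarded as a function from strings to pairs of bits.

Put $\ell_m=2^{2^m}$. The **scale** of a string $w$ is the least $m$ with $|w|\le\ell_m$. For $m\ge1$ we then have $\ell_m\le|w|^2$. From a functional one can compute a **reach** $a$: on inputs of scale $m$, all queries have scale at most $m+a$.

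For $E\subseteq\mathbb N$, let $X{\restriction}E$ consist of the members of $X$ whose scales are in $E$. Let $X_{<m}=X{\restriction}[0,m)$. When $E$ is used as a language, it stands for $\{0^{\ell_m}:m\in E\}$. We say that $C$ **knows** $E$ if $\{0^m:m\in E\}\le C$. This implies $E\le C$.

Let $d(m,E)$ be the distance from $m$ to $E$, and let $E^r=\{m:d(m,E)\le r\}$. We write:

- $E\preceq F$ if $E\subseteq^*F^r$ for some $r$;
- $E\approx F$ if $E\preceq F\preceq E$;
- $E\perp F$ if $E^r\cap F^r$ is finite for every $r$.

An infinite set is **sparse** if the gaps between its consecutive elements tend to infinity. For a partition $E_0|E_1$ of $\mathbb N$, the boundary $\partial E$ is the set of $m\ge1$ such that $m-1$ and $m$ lie in different parts.

**Definition 3.2.** Fix a language $C$. All the following notions are *over $C$*.

1. A functional $P$, here called a *predictor*, is **right about $X$ at $m$** if $P(X_{<m},C)$ agrees with $X$ on all strings of scale $m$.
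2. $X$ is **predictable on $G$** if some predictor is right about $X$ at almost all $m\in G$.
3. $E$ **supports** $X$ if $X$ is predictable on $\mathbb N\setminus E^r$ for some $r$.
4. $X$ is **hard on $G$**, with radius $r$, if for every predictor and almost all $m\in G$, the predictor is wrong about $X$ at some scale within $r$ of $m$.
5. $X$ and $Y$ are **incompatible** if, for every $O\ge C$, the equivalence $X\oplus O\equiv Y\oplus O$ implies $X\le O$.

Clearly $E$ supports $X{\restriction}E^r$, and supports persist when $C$ is replaced by a language above it.

**Fact 3.3.**

(a) If $X\oplus C\equiv Y\oplus C$ then, over $C$, the languages $X$ and $Y$ have the same supports and are hard on the same sets.

(b) If $E\le C$ and $E$ supports $X$ over $C$, then $X\oplus C\equiv(X{\restriction}E^r)\oplus C$ for all large $r$.

(c) For all $G$ and $C$, some $X=X{\restriction}G$ is hard on $G$ over $C$.

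(d) If $X_0\oplus X_1$ is hard on $\mathbb N$ over $C$ with radius $r$, there is a partition $G_0|G_1$ such that $X_i$ is hard on $G_i$ over $C$. It is obtained effectively from $r$ and programs for $X_0,X_1,C$.

(e) Suppose $E\perp F$ and $E\le C$. If $E$ supports $X$ and $F$ supports $Y$ over $C$, then $X$ and $Y$ are incompatible over $C$.

**Proof.** (a) Let $a$ be a reach for both reductions. Given a predictor $P$ for $X$, predict $Y$ at $m$ by running its reduction to $X\oplus C$. Answer queries to $X$ of scale at least $m-a$ recursively by $P$. Answer the others by the reduction to $Y\oplus C$, which then needs only $Y_{<m}$. The recursion has bounded depth, so this is a predictor. It is right at $m$ whenever $P$ is right throughout $[m-a,m+a]$. Both assertions follow.

(b) Look up strings whose scale is in $E^r$, and apply the predictor recursively to the others, with a table for its finitely many errors. A call at scale $m$ makes at most $\ell_m^c$ calls at smaller scales. The total is polynomial because $\ell_0\ell_1\cdots\ell_m\le\ell_m^2$.

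(c) At each scale $m\in G$, use $m+1$ different strings to defeat the first $m+1$ predictors.

(d) Let $h_i(m)$ be the least index below $m$ of a predictor that is right about $X_i$ at all scales within $r$ of $m$, or $m$ if there is none. Put $m$ in $G_0$ if $h_0(m)\ge h_1(m)$, and otherwise in $G_1$. Suppose one predictor succeeds for $X_i$ around infinitely many $m\in G_i$. Then both $h_0$ and $h_1$ are bounded on those $m$. So one pair of predictors succeeds for $X_0\oplus X_1$ infinitely often, a contradiction.

(e) Let $O\ge C$ and $X\oplus O\equiv Y\oplus O$. By (a), both $E$ and $F$ support $X$ over $O$. Use one predictor outside $E^r$ and the other on $E^r$, which is almost disjoint from $F^r$. Thus $\emptyset$ supports $X$ over $O$, and (b) gives $X\le O$. ∎

A **condition** is a language $\sigma$ of strings of scale below some specified $s$. A language $W$ *extends* it if $W_{<s}=\sigma$. We need the following effective Baire category theorem, in the spirit of [8].

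**Fact 3.4.** Let $\Omega$ be the space of all subsets of a fixed recursive language, and let $\mathcal K_0,\mathcal K_1,\dots$ be uniformly $\Pi^0_1$ subsets of $\Omega$. If every recursive member of $\Omega$ belongs to some $\mathcal K_e$, then some $\mathcal K_e$ contains all extensions in $\Omega$ of some condition $\sigma\in\Omega$.

**Proof.** Otherwise, at stage $e$, search for a proper extension of the current condition that witnesses nonmembership in $\mathcal K_e$. Every search succeeds. The union of the conditions is recursive and lies in no $\mathcal K_e$. ∎

## 4 The main theorem stated

**Theorem 4.1.** Let $\mathbf a,\mathbf b\in\mathbf R$, and let $\pi$ be an order isomorphism from $\{\mathbf x\in\mathbf R:\mathbf x\ge\mathbf a\}$ onto $\{\mathbf x\in\mathbf R:\mathbf x\ge\mathbf b\}$. Then $\mathbf a=\mathbf b$ and $\pi$ is the identity. In particular, $\mathbf R$ is rigid.

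The proof occupies Sections 5–9.

**Convention 4.2.** Fix $\pi$ and languages $A\in\mathbf a$, $B\in\mathbf b$. For each $X$, choose a language $X^+$ in $\pi(\deg(X\oplus A))$. For each $Y$, choose a language $Y^-$ in $\pi^{-1}(\deg(Y\oplus B))$. These operations preserve $\le$ and $\oplus$ up to equivalence, and

$$X^{+-}\equiv X\oplus A,\qquad Y^{-+}\equiv Y\oplus B.$$

They are not assumed to be effective.

The letters $C$ and $D$ will denote *constants*, meaning languages with $C\ge A$ and $D\ge B$. Incompatibility is defined from the order. So if $X,Y$ are incompatible over $C$, then $X^+,Y^+$ are incompatible over $C^+$. Every statement about $\pi$ has a mirror image about $\pi^{-1}$, which we use freely.

## 5 Separation is preserved

**Lemma 5.1.** Suppose $C$ knows $E$ and $F$, where $E\perp F$. Suppose $E$ supports $X$ and $F$ supports $Y$ over $C$. If $Y^+$ is hard on $G$ over $C^+$, then $X^+$ is predictable on $G^t$ over $C^+$ for every $t$.

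**Idea.** Cut the preimage of a test language $W$ into a part near $E$, a part near $F$, and the rest. Masking $X^+$ or $Y^+$ by $W$ shows that the image of the corresponding part must react to $W$ wherever $X^+$ or $Y^+$ is unpredictable. If both images react at the same scale, either can serve as the key to the same secret bit. This contradicts their incompatibility.

**Proof.** Hardness on $G$ implies hardness on $G^t$, so we may take $t=0$. Put $X_0=X^+$ and $X_1=Y^+$. Let $r$ be a radius of hardness for $X_1$, and suppose $X_0$ is not predictable on $G$. All functionals in this proof have access to $C^+$.

For a quadruple of functionals $e=(\Phi_0,\Phi_1,\Gamma_0,\Gamma_1)$, say that $W$ *fits* $e$ if

$$X_i=\Gamma_i\bigl(\Phi_i(W),\,X_i\triangle W\bigr)\qquad(i=0,1).$$

**Claim 1.** *Every recursive $W$ fits some $e$ for which $\Phi_0(W)$ and $\Phi_1(W)$ are incompatible over $C^+$.*

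We may assume $0\in E\cap F$. Let

$$V_0=\{m:2d(m,E)<d(m,F)\},\qquad V_1=\{m:2d(m,F)<d(m,E)\}.$$

These sets are known to $C$. Since $d(m,E)+d(m,F)\to\infty$, we have $V_0\perp V_1$, $E\perp\mathbb N\setminus V_0$ and $F\perp\mathbb N\setminus V_1$.

Let $Z=W^-$. Then $(Z{\restriction}V_i)^+\le W\oplus C^+$, so this language is $\Phi_i(W)$ for some $\Phi_i$. The two languages are incompatible over $C^+$ by Fact 3.3(e). Now put

$$O=C^+\oplus\Phi_0(W)\oplus(X_0\triangle W),\qquad U=\bigl(Z{\restriction}(\mathbb N\setminus V_0)\bigr)^+.$$

We have $W\le U\oplus\Phi_0(W)$ and $U\le W\oplus C^+$. Hence $U\oplus O\equiv W\oplus O\equiv X_0\oplus O$. But $U$ and $X_0$ are incompatible over $C^+$, again by Fact 3.3(e). So $X_0\le O$, which supplies $\Gamma_0$. The same argument supplies $\Gamma_1$, proving the claim.

Given $e$, let $a$ be a common reach for its four functionals. The *$e$-window at $m$* is the interval $[m-r,\,m+r+2a]$.

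**Claim 2.** *For every $e$ and every condition $\sigma$, one of the following holds.*

1. *Some finite extension of $\sigma$ does not fit $e$.*
2. *For arbitrarily large $m$, there are languages $u,u'$ with scales in the $e$-window at $m$ such that, for both $i$, the languages $\Phi_i(\sigma\cup u)$ and $\Phi_i(\sigma\cup u')$ differ at a string $v_i$ of scale at most $m+r+a$.*

Suppose the first alternative fails. By continuity, every extension of $\sigma$ fits $e$. Let $P_i$ be the predictor that at scale $n$ runs

$$\Gamma_i\bigl(\Phi_i(\sigma),\,(X_i)_{<n}\triangle\sigma\bigr).$$

For large $m$ and $u$ with scales in the window at $m$, put $\varphi_i(u)=\Phi_i(\sigma\cup u){\restriction}[0,m+r+a]$.

If $\varphi_i$ is constant, then $P_i$ is right about $X_i$ at every $n$ within $r$ of $m$. Indeed, $W=\sigma\cup(X_i{\restriction}[n,\infty))$ fits $e$, and $X_i\triangle W=(X_i)_{<n}\triangle\sigma$. Moreover, $\Phi_i(W)$ agrees with $\Phi_i(\sigma)$ at all scales that $\Gamma_i$ can query.

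There are arbitrarily large $m\in G$ at which $P_0$ is wrong. For almost all of them, $P_1$ is wrong within distance $r$. At such $m$, both $\varphi_0$ and $\varphi_1$ are nonconstant. Two nonconstant functions on the same set separate a common pair of arguments. This proves the claim.

We now construct $W$ by finite extensions, together with languages $O_e$. The language $O_e$ is the join of:

- $C^+$;
- $W$, with the windows used for $e$ erased;
- a record for each window used for $e$, giving its position, the candidates $u,u'$, the strings $v_0,v_1$ written bit by bit, and the two values $\Phi_i(\sigma\cup u)(v_i)$.

Each record is stored at the scales of its window.

At stage $(e,j)$, search for a witness to either alternative of Claim 2, with any window lying above the current condition $\sigma$. If the first alternative is found, properly extend $\sigma$ so that no further extension fits $e$.

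If the second is found, write the record and choose $w\in u\triangle u'$. Run the $j$th functional on $w$ with oracle $O_e$, taking its last two components to be empty above the window. This oracle does not depend on which candidate will be used. Extend $\sigma$ by whichever of $u,u'$ makes the answer wrong about $W(w)$. Then extend it by empty scales beyond all queries made.

The resulting $W$ and $O_e$ are recursive. Take $e$ as in Claim 1. The first alternative was never found for this $e$, so $W\not\le O_e$.

On the other hand, $W\le\Phi_i(W)\oplus O_e$ for each $i$. Outside the windows, $O_e$ contains $W$. Inside a window, the bit $\Phi_i(W)(v_i)$ identifies the candidate that was used. This takes polynomial time because the $e$-windows have a fixed width. Therefore

$$\Phi_0(W)\oplus O_e\equiv W\oplus O_e\equiv\Phi_1(W)\oplus O_e,$$

and this degree is not below $O_e$. This contradicts incompatibility. ∎

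## 6 Transporting sets of scales

**Definition 6.1.** Write $E\to F$ if for every constant $C$ there is a constant $D$ such that, for all $X$,

$$E\text{ supports }X\text{ over }C\quad\Longrightarrow\quad F\text{ supports }X^+\text{ over }D.$$

Write $E\leftarrow F$ for the mirror image, which carries supports from $F$ to $E$ by $Y\mapsto Y^-$. Write $E\leftrightarrow F$ if both hold.

It is essential that $D$ does not depend on $X$.

**Fact 6.2.** The following statements and their mirror images hold.

(a) If $E'\preceq E\to F\preceq F'$, then $E'\to F'$.

(b) If $E\to F$ and $E'\leftarrow F$, then $E\preceq E'$.

(c) If $F_0|F_1$ is a partition, $E\to F_0$ and $E\to F_1$, then $E\to\partial F$.

(d) If $E$ is finite, then $E\leftrightarrow\emptyset$. If $E\leftrightarrow F$ and $E$ is finite, then $F$ is finite.

**Proof.** Part (a) is immediate.

For (b), composing the arrows gives a constant $C'$ over which $E'$ supports every $X=X{\restriction}E$. Take such an $X$ that is hard on $E$ over $C'$. Almost every point of $E$ must then be within a fixed distance of $E'$.

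For (c), enlarge $D$ so that it knows $F_0$. The two predictors combine into one that works outside $F_0^r\cap F_1^r$, and this intersection is contained in $(\partial F)^r$.

Part (d) follows from Fact 3.3(b) and the mirror image of (b). ∎

**Lemma 6.3.** For every partition $E_0|E_1$ there is a partition $F_0|F_1$ with $E_i\leftarrow F_i$ for both $i$.

**Idea.** Take a language that is hard at all scales, and cut its preimage along the given partition. Every scale is hard for the image of one of the two pieces. This defines $F_0|F_1$.

**Proof.** Let $C$ know $E_0$. Let $L$ be hard on $\mathbb N$ over $C^+$, and put $K=L^-$. For every partition $P_0|P_1$ known to $C$,

$$(K{\restriction}P_0)^+\oplus(K{\restriction}P_1)^+\oplus C^+\equiv L\oplus C^+.$$

Fact 3.3(a),(d) gives an *associated partition*, on whose $i$th part $(K{\restriction}P_i)^+$ is hard over $C^+$. The two pieces always reduce to $L\oplus C^+$. So all associated partitions belong to one uniformly recursive family, and some $D_0\ge C^+$ knows them all. Let $F_0|F_1$ be associated with $E_0|E_1$.

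By symmetry it suffices to prove $E_0\leftarrow F_0$. Let a constant $D$ be given. We may assume $D\ge D_0$. Suppose $F_0$ supports $Y$ over $D$, but $E_0$ does not support $Y^-$ over $D^-$.

List the predictors, repeating each infinitely often. By search, enumerate $m_0<m_1<\cdots$ such that $d(m_j,E_0)\ge2j$ and the $j$th predictor is wrong about $Y^-$ at $m_j$. Slow the enumeration so that $m_j$ takes more than $m_j$ steps to appear, and at most one term appears per step. Let $g(m)$ count the terms appearing in the first $m$ steps. Put

$$P_1=\{m:d(m,E_0)\ge g(m)\},\quad P_0=\mathbb N\setminus P_1,\quad Q=\{m:d(m,E_0)\ge2g(m)\}.$$

These sets are known to $C$. The function $g$ tends to infinity in steps of at most one, so $E_0\perp P_1$ and $P_0\perp Q$. Also $g(m_j)\le j$, so every $m_j$ lies in $Q$. Thus $Y^-$ is not predictable on $Q$ over $D^-$.

Let $G_0|G_1$ be associated with $P_0|P_1$, and let $X=X{\restriction}Q$ be hard on $Q$ over $D^-$. We apply Lemma 5.1 three times.

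1. Applied to $K{\restriction}P_1$ and $K{\restriction}E_0$, it makes $(K{\restriction}P_1)^+$ predictable on every $F_0^t$. This language is hard on $G_1$. Hence $F_0\perp G_1$.
2. Applied to $X$ and $K{\restriction}P_0$, it makes $X^+$ predictable on $G_0$ over $C^+$. Hence $G_1$ supports $X^+$ over $D$.
3. The constant $D$ knows $F_0$ and $G_1$, and $X^{+-}$ is hard on $Q$ over $D^-$. So the mirror image, applied to $Y$ and $X^+$, makes $Y^-$ predictable on $Q$ over $D^-$.

This is a contradiction. ∎

The next lemma turns arrows into algorithms. The constant witnessing $E_i\to F_i$ is needed to prove the algorithm correct, but not to run it.

**Lemma 6.4.** Suppose $E_0\cup E_1\leftarrow F$, and let $C$ be a constant that this arrow supplies for $B$. If $E_0\cup E_1=\mathbb N$, we may take $C=A$. Suppose also that $E_i\to F_i$ for both $i$. Then there are a number $t$ and a polynomial time algorithm with oracle $(C\oplus E_0\oplus E_1)^+$ which, for almost all $m\in F$, outputs on input $0^{\ell_m}$ an $i$ with $m\in F_i^t$.

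**Proof.** Put $C_1=C\oplus E_0\oplus E_1$. Let $W$ be a recursive subset of $\{0^{\ell_m}:m\in F\}$, and put $Z=W^-$. By Fact 3.3(b), for some $s$,

$$Z\oplus C_1\equiv(Z{\restriction}E_0^s)\oplus(Z{\restriction}E_1^s)\oplus C_1.$$

Write $(Z{\restriction}E_i^s)^+=\Phi_i(W)$, where functionals have access to $C_1^+$. There is a constant $D$, independent of $W$, such that for suitable $\Psi,P_0,P_1,r,n$:

- $W=\Psi(\Phi_0(W),\Phi_1(W))$;
- $P_i$ is right about $\Phi_i(W)$ over $D$ at every scale above $n$ outside $F_i^r$.

These requirements are $\Pi^0_1$ in $W$, uniformly in the indices. By Fact 3.4, one choice of indices satisfies them for all $W$ extending some condition $\sigma$. Let $a$ be a common reach.

Given large $m\in F$, run $\Psi$ on $0^{\ell_m}$ for both $W=\sigma$ and $W=\sigma\cup\{0^{\ell_m}\}$. The outputs differ, so some query to $\Phi_0$ or $\Phi_1$ is answered differently in the two runs. Output the index $i$ of the first such query.

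The least scale $m'$ at which the two versions of $\Phi_i(W)$ differ is within $a$ of $m$. At $m'$, the predictor $P_i$ gives the same answers for both versions, so it is wrong about one of them. Thus $m'\in F_i^r$ and $m\in F_i^{r+a}$. ∎

**Proposition 6.5.** For every sparse $M$ there is $N$ with $M\leftrightarrow N$ and $N\le M^+$.

**Proof.** Choose a partition with $\partial E=M\setminus\{0\}$. Then $E_0,E_1\le M$. We first show that any partition $F_0|F_1$ with $E_i\leftarrow F_i$ also satisfies

$$E_i\to F_i\quad(i=0,1),\qquad M\leftrightarrow\partial F.\tag{1}$$

The mirror image of Lemma 6.3 gives a partition $E_0'|E_1'$ with $E_i'\to F_i$. By Fact 6.2(b), $E_i'\preceq E_i$. So, for some $r$, almost every point of $E_i$ farther than $r$ from $E_{1-i}$ lies in $E_i'$. The intervals of $E_i$ have lengths tending to infinity. Therefore $E_i\preceq E_i'$, and $E_i\to F_i$. Since $M\preceq E_i$ and $\partial F\preceq F_i$ for both $i$, Fact 6.2(a),(c) gives $M\leftrightarrow\partial F$.

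Now take $F_0|F_1$ from Lemma 6.3, and apply Lemma 6.4 with $F=\mathbb N$. Its outputs define a partition $F_0'|F_1'$ with $F_i'\le M^+$ and $F_i'\preceq F_i$. Thus $E_i\leftarrow F_i'$. By (1), $N=\partial F'$ is as required. ∎

## 7 Corresponding sparse sets are enumerated in step

Throughout this section, $M=\{m_0<m_1<\cdots\}$ and $N=\{n_0<n_1<\cdots\}$ are sparse, and $M\leftrightarrow N$. Put $M_S=\{m_k:k\in S\}$, and define $N_S$ likewise. Let $\mathfrak B$ be the Boolean algebra of recursive subsets of $\mathbb N$ modulo finite sets. Equations involving its elements are understood modulo finite sets.

We will repeatedly use one consequence of sparseness. For large $k$, a fixed functional working at scale $m_k$ cannot reach $m_{k+1}$. The same holds for $N$.

**Lemma 7.1.** There are an automorphism $\theta$ of $\mathfrak B$ and constants $C\ge M$ and $D=C^+\ge N$ such that, for every $S$,

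$$M_S\leftrightarrow N_{\theta S}\qquad\text{and}\qquad(M_S\oplus C)^+\equiv N_{\theta S}\oplus D.\tag{2}$$

**Proof.** By Proposition 6.5 or Fact 6.2(d), $M_S\leftrightarrow N'$ for some $N'$. Fact 6.2(b) gives $N'\preceq N$, so $N'\approx N_T$ for some $T$. Put $\theta S=T$.

On subsets of a sparse set, $\preceq$ is $\subseteq^*$. So Fact 6.2(b) shows that $\theta$ is well defined and preserves and reflects inclusion. The mirror argument shows that it is onto.

Apply Lemma 6.4 with $E_0=M_S$, $E_1=M\setminus M_S$ and $F=N$. It gives

$$N_{\theta S}\le(C_0\oplus M_S\oplus M)^+\oplus N,$$

with $C_0$ independent of $S$. Symmetrically, $M_S\le(D_0\oplus N_{\theta S}\oplus N)^-\oplus M$. Take $C=C_0\oplus M\oplus(D_0\oplus N)^-$. ∎

Formula (2) persists when $C$ is enlarged and $D$ is replaced by the new $C^+$.

**Lemma 7.2.** $\theta(S+1)=\theta S+1$ for all $S$.

**Idea.** Delaying every bit by one place gives the largest part of a sequence that is of no help in computing the sequence.

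**Proof.** Call $S'$ *small in* $S$ if $M_{S'}\le M_S\oplus C$ and, for every $O\ge C$,

$$M_S\le M_{S'}\oplus O\quad\Longrightarrow\quad M_S\le O.$$

The set $S+1$ is small in $S$. Indeed, a reduction of $M_S$ to $M_{S+1}\oplus O$ computes $S(k)$ from $S\cap[0,k)$ and $O$ for large $k$. So the bits can be computed successively from $O$ alone.

Conversely, let $S'$ be small in $S$. For large $k$, its reduction computes $S'(k)$ from $S\cap[0,k]$ and $C$. Let $K$ be the set of those $k$ for which changing only $S(k)$ changes the answer. Membership of $k$ in $K$ can be tested from $S\cap[0,k)$ and $C$.

Put $O=M_{S\setminus K}\oplus C$. We compute the bits of $S$ successively from $M_{S'}\oplus O$, using $S'(k)$ when $k\in K$ and using $O$ otherwise. Smallness gives $M_S\le O$.

For large $k\in K$, the part of $O$ that this last reduction can reach is computable from $S\cap[0,k)$ and $C$. Hence so are $S(k)$ and $S'(k)$. For $k\notin K$, the bit $S'(k)$ does not depend on $S(k)$ in the first place. All these computations take time polynomial in $\ell_{m_k}$. Thus $M_{S'}\le M_{S+1}\oplus C$.

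So $M_{S+1}\oplus C$ has the greatest degree among the $M_{S'}\oplus C$ with $S'$ small in $S$. The same holds for $N$ and $D$. Writing $\alpha S=\theta(S+1)$ and $\beta S=\theta S+1$, we obtain from (2)

$$N_{\alpha S}\oplus D\equiv N_{\beta S}\oplus D\qquad\text{for all }S.$$

If the automorphisms $\alpha$ and $\beta$ differ, there is an infinite $S_0$ such that $\alpha S_0$ and $\beta S_0$ are almost disjoint. Choose $D_1\ge D\oplus N_{\alpha S_0}$. Since $N_{\alpha S_0}\perp N_{\beta S_0}$, Fact 3.3(e) gives $N_{\beta S}\le D_1$ for every $S\subseteq S_0$. Thus every recursive subset of the infinite set $N_{\beta S_0}$ reduces to $D_1$. Diagonalization rules this out. ∎

**Lemma 7.3.** Let $f$ be a strictly increasing recursive function, and put $H(T)=\theta(f[\theta^{-1}T])$. There is a one-to-one partial recursive function $p$, with recursive domain, such that $H(T)=p^{-1}[T]$ for all $T$.

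**Idea.** We show that $H$ acts locally on finite blocks. The fact that $H(T)$ is computable from $T$ then forces one system of local rules to work for all $T$.

**Proof.** Choose a recursive sequence $0=x_0<x_1<\cdots$ with $f(x_{i+1})\le x_{i+2}$, and call the intervals $[x_i,x_{i+1})$ *blocks*. Write $\theta\{x_0,x_1,\dots\}=\{y_0<y_1<\cdots\}$ with $y_0=0$. Put $J_i=[y_i,y_{i+1})$ and $I_i=J_{i-1}\cup J_i$, with $J_{-1}=\emptyset$.

Modulo finite sets, $U$ is a union of blocks exactly when $U\triangle(U+1)\subseteq^*\{x_0,x_1,\dots\}$. For such $U$, let $U^*$ consist of its blocks and their immediate successors. This is the least union of blocks almost containing $U\cup(U+1)$.

By Lemma 7.2, $\theta$ carries these notions to the corresponding notions for the intervals $J_i$. Since $f[U]\subseteq U^*$, we get $H(V)\subseteq^*V^*$ for every union $V$ of intervals $J_i$. As $H$ preserves inclusion and symmetric difference, we obtain:

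> **Locality.** If $T$ and $T'$ agree on $I_i$ for all $i$ in a recursive set, then $H(T)$ and $H(T')$ agree on $J_i$ for almost all $i$ in that set.

We have $M_{f[S]}\le M_S\oplus M_{f[\mathbb N]}\oplus C$. By (2), $N_{H(T)}\le N_T\oplus N_{H(\mathbb N)}\oplus D$. Hence there is an effective list of total operators $\Phi_e$ with two properties: $\Phi_e(T)(l)$ depends only on $T\cap[0,l]$, and each $T$ satisfies $H(T)=^*\Phi_e(T)$ for some $e$.

For each $e$ and finite $\sigma\subseteq\mathbb N$, define a *rule* $\rho=\rho^{e,\sigma}$ by

$$\rho_i(u)=\Phi_e(\sigma\cup u)\cap J_i\qquad(u\subseteq I_i).$$

It *works for* $T$ if $\rho_i(T\cap I_i)=H(T)\cap J_i$ for almost all $i$.

*Any three sets $T_0,T_1,T_2$ have a common rule.* Otherwise, build $T$ by finite extensions, visiting each $e$ infinitely often. Given the current finite part $\sigma$, find $j\le2$ and a new interval $I_i$ on which $\rho^{e,\sigma}$ fails for $T_j$. Make $T$ empty from the current position up to $I_i$, and equal to $T_j$ on $I_i$.

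Take $e$ with $H(T)=^*\Phi_e(T)$. For some $j$, the sets $H(T)$ and $H(T_j)$ differ on $J_i$ for infinitely many $i$ used with $j$. This contradicts locality.

*One rule works for all sets.* Construct test sets $T_0,T_1$ as follows. For $c\in\{0,1\}$, the intervals $I_i$ with $i\equiv c\pmod2$ are disjoint. At each such $i$, take the least triple $(\rho,\rho',t)$ with code at most $i$ that has not been used for $T_c$ and satisfies $\rho_i\ne\rho'_i$. Let $T_c\cap I_i$ be an argument on which they differ. If there is no such triple, let it be empty.

Two rules that differ for infinitely many $i$ then differ infinitely often on $T_0$ or on $T_1$. So all rules working for both test sets agree for almost all $i$. By the preceding step, any one of them, say $\rho$, works for every recursive set.

For almost all $i$, the map $\rho_i$ preserves $\emptyset$, unions and intersections. Otherwise, counterexamples on infinitely many disjoint intervals $I_i$ could be assembled into recursive sets, contradicting the same properties of $H$. Thus, for almost all $i$ and all $l\in J_i$, the family $\{u:l\in\rho_i(u)\}$ is empty or consists of the sets containing a point $p(l)\in I_i$. This defines a finite-to-one $p$ with $H(T)=p^{-1}[T]$.

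Finally, $H$ maps onto the recursive subsets of $H(\mathbb N)$. If $p$ identified infinitely many pairs, some recursive subset of its domain would split infinitely many of them, and so would not be in the range of $H$. Deleting finitely many points therefore makes $p$ one-to-one. ∎

**Lemma 7.4.** After deleting finitely many points from $M$ or from $N$, we have $\theta S=S$ for all $S$.

**Proof.** We use the following observation. Let two finite-to-one partial recursive maps have recursive domains and almost the same preimages of each recursive set. Then they agree almost everywhere, since otherwise a recursive set could separate their values infinitely often.

*Multiplication.* Apply Lemma 7.3 to $f(k)=qk$, where $q\ge1$. By Lemma 7.2, $H(T+1)=H(T)+q$. So the domain of $p$ is almost invariant under adding $q$, and $p(l+q)=p(l)+1$ almost everywhere on it. As $p$ is one-to-one, its domain is almost a single residue class. Hence, for some integer $c_q$,

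$$\theta(qS)=q\,\theta S+c_q\qquad\text{for all }S.$$

Computing $\theta(2qS)$ in two ways gives $c_q=(q-1)c_2$. Deleting points from $M$ or $N$ lets us replace $\theta S$ by $\theta S+c_2$. After doing so, $\theta$ commutes with multiplication by every $q$. In particular, it fixes every residue class.

*Exponentiation.* Apply Lemma 7.3 to $f(k)=2^k$. Now $H(T+1)=2H(T)$, so $p(2l)=p(l)+1$ almost everywhere on the domain of $p$. By injectivity, this domain is almost a single orbit of doubling. Writing $2^S=\{2^k:k\in S\}$, we get $\theta(2^S)=c\cdot2^{\theta S}$ for a positive dyadic rational $c$.

For odd $q$, let $S$ consist of the multiples of the order of $2$ modulo $q$. Then $2^S\subseteq q\mathbb N+1$. Applying $\theta$ gives $c\equiv1\pmod q$. Since $q$ was any odd number, $c=1$.

*Arbitrary sets.* Given $S$, take a register machine deciding it [9]. Code its configurations by products of prime powers, as in [2]. Use one prime for each register and one for the instruction number, with $2^k$ the initial configuration on input $k$. At every step, also multiply by a further prime large enough to make the code increase.

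The one-step map $\lambda$ is defined on a union of residue classes modulo a fixed integer. On each class it has the form $x\mapsto(u/v)x$, where $v$ divides every member of the class. Therefore $\theta(\lambda[U])=\lambda[\theta U]$ for all $U$. The rejecting instruction is recognized by a union $R$ of residue classes.

Let $U$ contain all configurations in the computations on inputs from $S$. It is recursive because the codes increase. We have

$$2^S\subseteq U,\qquad\lambda[U]\subseteq U,\qquad U\cap R=\emptyset.$$

The same relations hold for $\theta S$ and $\theta U$, with finitely many exceptions. For large $k\in\theta S$, the computation starting at $2^k$ stays above all exceptions. It therefore stays in $\theta U$ and never rejects, so $k\in S$. Thus $\theta S\subseteq^*S$. Applying this to the complement of $S$ gives equality. ∎

## 8 Sparse sets stay where they are

**Lemma 8.1.** If $M$ and $N$ are sparse and $M\leftrightarrow N$, then $M\approx N$.

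**Idea.** If $n_k$ is far below $m_k$, the image of a table at scale $m_k$ is a much smaller table. List that table, one bit at a time, on the following points of $N$. Pulling the list back compresses the original table.

**Proof.** We keep the notation of Section 7 and assume $\theta$ is the identity. It suffices to show that $m_k-n_k$ is bounded. By symmetry, suppose it is unbounded above.

Choose a recursive sequence $k_0<k_1<\cdots$ with $m_{k_j}-n_{k_j}\to\infty$ and

$$f_j:=k_j+s_j+1<k_{j+1},$$

where $s_j$ is the number of strings of scale below $m_{k_j}$. Put $K=\{k_j:j\in\mathbb N\}$ and $K'=\{f_j:j\in\mathbb N\}$. Enlarge $C$ so that $M_K,M_{K'}\le C$, and so that $D=C^+$ serves for both arrows $M_K\to N_K$ and $M_{K'}\to N_{K'}$ with initial constant $A$. By (2), $N_K,N_{K'}\le D$.

Let $X=X{\restriction}M_K$. Form $\widehat X$ by padding each $w\in X$ of scale $m_{k_j}$ to a string $w10\cdots0$ of length $\ell_{m_{f_j}}$. Then $\widehat X\le X\oplus C$. By Fact 3.3(b), for some $r$,

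$$X^+\oplus D\equiv(X^+{\restriction}N_K^r)\oplus D,\qquad\widehat X^+\oplus D\equiv(\widehat X^+{\restriction}N_{K'}^r)\oplus D.$$

Let $T$ consist of the numbers $k_j+i$, with $1\le i\le s_j$, such that the $i$th string in length-lexicographic order belongs to $X^+$. Then $N_T\le X^+\oplus D$.

We claim that $\widehat X^+\le N_T\oplus D$. It suffices to consider inputs of scale within $r$ of some $n_{f_j}$. Run the reduction of $\widehat X^+$ to $(X^+{\restriction}N_K^r)\oplus D$. For large $j$, it cannot reach scale $n_{k_{j+1}}-r$. Every query that could have a positive answer from the first oracle therefore has scale at most $n_{k_j}+r<m_{k_j}$. It is among the first $s_j$ strings, and its answer is recorded in $N_T$ below $n_{f_j}$. This proves the claim.

Pulling back by (2), we obtain

$$M_T\le X\oplus C,\qquad\widehat X\le M_T\oplus C.$$

So every recursive $X=X{\restriction}M_K$ satisfies $\widehat X=\Gamma(\Delta(X)\cap M)$ for some functionals $\Gamma,\Delta$ with access to $C$. By Fact 3.4, one pair of functionals works for all such $X$ extending some condition.

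Fix a large $j$ and put $m=m_{k_j}$. Varying $X$ at scale $m$ gives at least $2^{2^{\ell_m}}$ possibilities for $\widehat X$ at scale $m_{f_j}$. There, $\Gamma$ can see only the first $f_j+1$ points of $M$. So there are at most $2^{f_j+1}$ possibilities. But

$$f_j+1\le m+2^{\ell_{m-1}+1}+2<2^{\ell_m},$$

a contradiction. ∎

**Proposition 8.2.** Every sparse $M$ satisfies $M\le M^+$ and $M\le M^-$.

**Proof.** Take $N\le M^+$ with $M\leftrightarrow N$. We first show $N\approx M$.

Suppose $N\not\preceq M$. Choose a sparse $N_1\subseteq N$ along which the distance to $M$ tends to infinity. The mirror image of Proposition 6.5 gives $M_1\leftrightarrow N_1$. By Fact 6.2, $M_1$ is infinite and $M_1\preceq M$. We may therefore replace $M_1$ by a sparse subset of $M$ equivalent to it under $\approx$. Lemma 8.1 gives $M_1\approx N_1$, a contradiction.

Thus $N\preceq M$. As $N$ is infinite, it is equivalent under $\approx$ to a sparse set. Lemma 8.1 now gives $N\approx M$.

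It remains to remove the bounded error. Choose $r$ with $M\subseteq^*N^r$ and $N\subseteq^*M^r$, and put $q=2r+1$. Apply what we have proved to each set $M\cap(q\mathbb N+j)$, for $j<q$. This gives $N_j\le M^+$ equivalent to that set under $\approx$; take $N_j=\emptyset$ if the set is finite. Let $t$ serve as the radius in all these equivalences. For large $m$,

$$m\in M\iff d(m,N)\le r\ \text{ and }\ d(m,N_{m\bmod q})\le t.$$

The forward implication is clear. For the converse, the first inequality gives a point of $M$ within $2r$ of $m$. The second gives a point of $M$ within $2t$ of $m$ that is congruent to $m$ modulo $q$. By sparseness these points coincide. Since $q>2r$, they equal $m$.

The displayed test takes polynomial time with oracle $M^+$. The mirror argument gives $M\le M^-$. ∎

## 9 Completing the proof

Call $X$ **fixed** if $X\le X^+$ and $X\le X^-$. For a fixed $X$ we have

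$$X^+\equiv X\oplus B,\qquad X^-\equiv X\oplus A.\tag{3}$$

Indeed, $X\oplus B\le X^+$, while $X\le X^-$ gives $X^+\le X^{-+}\equiv X\oplus B$. The other equivalence is symmetric. Joins of fixed languages are fixed. Finite sets of scales are fixed, and so are sparse sets by Proposition 8.2.

**Lemma 9.1.** Every language is fixed.

**Idea.** A failure of reducibility can be witnessed on a sparse sequence of inputs, provided their addresses are supplied by an oracle. Addresses are exponentially shorter than tables, so a few repetitions bring us down to sparse sets of scales.

**Proof.** Put $u_0(m)=\lfloor m/4\rfloor$ and $u_{j+1}(m)=2^{u_j(m)}$. Number the strings of each scale from $0$ in length-lexicographic order, and call these numbers *addresses*. Say that $X$ has *level $j$* if, for almost all $m$, its members of scale $m$ have addresses below $u_j(m)$. Every language has level $4$. We show by induction that all languages of level $j$ are fixed.

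Suppose $X$ has level $j$ and $X\not\le X^+$. We construct scales $m_k$ with $m_{k+1}>4m_k$, and strings $w_k$ of scale $m_k$ with addresses $x_k<u_j(m_k)$. An oracle $Z$ describes these choices. It is the join of $\{m_k:k\in\mathbb N\}$ and a second component:

- If $j=0$, the second component is the sparse set $\{m_k-x_k:k\in\mathbb N\}$.
- If $j>0$, it stores the binary digits of $x_k$, least significant first, on the first strings of scale $m_k$. This component has level $j-1$.

In either case $Z$ will be fixed, and $w_k$ can be recovered from $Z$ in time polynomial in $\ell_{m_k}$.

At stage $k$, only finitely much of $Z$ has been specified. Search for a sufficiently large scale $m$ and a string $w$ of scale $m$, with address below $u_j(m)$, having the following property. If the description of $w$ is added to $Z$ and nothing further is added, then the $k$th functional, with oracle $X^+\oplus Z$ and input $0^{\ell_m}$, gives an answer different from $X(w)$.

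Such a pair exists. Otherwise, simulating this finite version of $Z$ from $w$ would give $X\le X^+$. Make this pair $(m_k,w_k)$, and place all later entries beyond the queries made so far.

Let $V=\{m_k:w_k\in X\}$. By construction,

$$V\le X\oplus Z,\qquad V\not\le X^+\oplus Z.$$

But $V$ is finite or sparse, so it is fixed. Using (3) for $Z$, we obtain

$$V\le V^+\le X^+\oplus Z^+\equiv X^+\oplus Z,$$

a contradiction. Hence $X\le X^+$. The mirror argument gives $X\le X^-$. ∎

**Proof of Theorem 4.1.** By Lemma 9.1, (3) holds for every $X$. Since $A^+\equiv B$, it gives $A\le B$. Since $B^-\equiv A$, it gives $B\le A$. Thus $\mathbf a=\mathbf b$. For $X\ge A$, it now gives $X^+\equiv X$, so $\pi$ is the identity. ∎

## 10 Comparison with earlier work

Haught and Slaman's theorem [5] shows that rigidity can fail in an ideal of $\mathbf R$. There is no conflict with ours. The proof repeatedly passes to constants, test languages and computation histories far more complex than the degree being examined, and an ideal need not contain them.

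The rigidity proof for the Turing degrees [10] starts from the Slaman–Woodin representation of automorphisms by arithmetic functions. Kjos-Hanssen [6] adapted it to automorphisms of the truth-table degrees induced by Baire measurable functions. We make no regularity assumption on $\pi$. Category is applied only to the reductions witnessing finitely many order relations at a time.

Several of our tools are borrowed. The slowed enumeration in Lemma 6.3 is Ladner's looking-back technique [7]. Boolean algebras of degrees below very sparse sets were studied by Ambos-Spies [1]. The coding in Lemma 7.4 is due to Minsky [9] and Conway [2]. Sections 6 and 7 have set-theoretic counterparts in the rigidity theory of Higson coronas [14] and reduced products [4]. In that theory, additional set-theoretic axioms force a map between quotients to come from a map of points. Here that role is played by the reduction computing $H(T)$ from $T$.

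## 11 What remains open

In a countable structure, every automorphism orbit is definable by a formula of $L_{\omega_1\omega}$ [11]. Theorem 4.1 therefore implies that each degree in $\mathbf R$, including the degree of the NP-complete problems, has such a definition from the order alone. Our argument does not decide whether these definitions can be made first-order.

It also does not determine which ideals of $\mathbf R$ are rigid. The degrees of the elementary recursive languages and of the primitive recursive languages are natural next cases. For them, the unbounded searches used above would have to be replaced by constructions with controlled running times.
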